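# Integral Chow groups of intersections of quadrics: the sharp range of triviality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^n$ be an intersection of $r$ quadrics over an algebraically closed field of characteristic not 2. We prove that $\deg\colon CH_i(X)\to\mathbb Z$ is surjective if $n-2i\ge 2^{r-1}$ and injective if $n-2i\ge\max(2r,\,2^{r-1}-2)$. Both exponential bounds are optimal for large $i$, even for smooth complex $X$. Consequently, Paranjape's conjecture for intersections of $r$ quadrics, known with rational coefficients, holds with integral coefficients if and only if $r\le4$. Our examples also show that the integral Hodge conjecture fails for a very general intersection of four quadrics in $\mathbb P^9$, which is a Fano fivefold.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $\ne2$, and $r\ge2$ and $i\ge0$ are integers. Chow groups have integral coefficients.

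### Previous results

Let $X\subset\mathbb P^n$ be a smooth complete intersection of $r$ quadrics, and put $\kappa=\lfloor n/2\rfloor-r+1$. Paranjape's conjecture [Pa] predicts that $CH_i(X)\otimes\mathbb Q\simeq\mathbb Q$ for $i<\kappa$, that is, for
$$n-2i\ge 2r .$$
Bernardara and Tabuada [BT, Theorem 1.2] proved this by categorical methods for two quadrics and for three odd-dimensional quadrics, when $k\subseteq\mathbb C$. The strongest known result is due to Otwinowska [Ot], who proved it for every $r$. For other multidegrees see [ELV] and [HI]. All these results have rational coefficients, so they say nothing about torsion or about which degrees occur.

The integral results that I know in the range $i<\kappa$ concern small $i$ or small dimension. Zero-cycles were treated by Roitman [Roi]. One-cycles were treated by Tian and Zong [TZ], who proved that they are generated by lines on complex Fano complete intersections of index at least 2; see also [MP]. Montero and Rosas-Soto [MR] study the integral Chow groups of complete intersections of Hodge level one, in particular of fivefolds cut out by two or three quadrics.

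### New results

**Theorem A.** *Let $X\subset\mathbb P^n_k$ be the zero scheme of any $r$ quadratic forms. It need not be smooth or a complete intersection. Consider $\deg\colon CH_i(X)\to\mathbb Z$.*

1. *If $n-2i\ge2^{r-1}$, then $\deg$ is surjective.*
2. *If $n-2i\ge\max(2r,\,2^{r-1}-2)$, then $\deg$ is injective.*
3. *If $n-2i\ge2r$, then the kernel of $\deg$ is killed by $2^{2^r}$ and its cokernel by $2^r$. In particular $CH_i(X)[\frac12]\simeq\mathbb Z[\frac12]$.*

Part (2) comes from a comparison theorem. Let $q_1,\dots,q_r$ be the forms defining $X$, and let $K=k(\mathbb P^{r-1})$. Let $Q_\eta\subset\mathbb P^n_K$ be the generic quadric $\sum t_aq_a=0$ of the linear system. It contains $X_K$.

**Theorem B.** *For $X$ as in Theorem A, if $n-2i\ge\max(2r,\,2^{r-2}+2)$, then the map*
$$CH_i(X)\longrightarrow CH_i(Q_\eta),\qquad [Z]\longmapsto[Z_K],$$
*is an isomorphism.*

For $r\le5$, Theorem B covers the whole range $i<\kappa$.

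The next theorem shows that neither exponential bound in Theorem A can be lowered, even by one.

**Theorem C.** *Assume that $k$ is not algebraic over a finite field; for example $k=\overline{\mathbb Q}$ or $\mathbb C$. Write $n=2i+\delta$.*

1. *Suppose that $r\ge4$, $\;r+1\le\delta\le2^{r-1}-1$ and $i\ge(r-2)2^{r-3}$, or that $(r,n,i)=(4,9,2)$. Then there is a smooth complete intersection of $r$ quadrics in $\mathbb P^n_k$ on which every $i$-cycle has even degree. Over $\mathbb C$, a very general one has this property.*
2. *Suppose that $r\ge5$, $\;2r\le\delta\le2^{r-1}-3$ and $i\ge(r-2)2^{r-3}+2$, or that $(r,n,i)=(5,30,10)$. Then there is a smooth complete intersection $X$ of $r$ quadrics in $\mathbb P^n_k$ such that $CH_i(X)$ contains an element of order 2 that is not algebraically equivalent to zero.*

**Corollary D.** *Let $k=\mathbb C$ and fix $r\ge2$.*

1. *One has $CH_i(X)\simeq\mathbb Z$ for all smooth complete intersections $X$ of $r$ quadrics and all $i<\kappa$ if and only if $r\le4$.*
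2. *All smooth complete intersections of $r$ quadrics satisfy the integral Hodge conjecture outside the middle degree if and only if $r\le3$. It fails for 2-cycles on a very general intersection of four quadrics in $\mathbb P^9$.*

In particular, the main theorem of [BT] holds over $\mathbb Z$, for up to four quadrics, with no parity or smoothness hypothesis, and in every characteristic $\neq 2$. We make no claim about other multidegrees.

The linear bound $2r$ in Theorem A(2) is also optimal, for a known reason. For smooth complex $X$, the primitive cohomology has Hodge coniveau exactly $\kappa$, which forces $CH_\kappa(X)\otimes\mathbb Q\not\simeq\mathbb Q$ by [Vo, Theorem 10.31].

### Method and credits

We use the Cayley trick in the form used by Colliot-Thélène and Levine [CL] for degrees of zero-cycles: the complement of the universal quadric is an affine bundle over $\mathbb P^n\setminus X$. To control torsion we compute a Chow group with coefficients of this complement, fibre by fibre, using the Tsen–Lang theorem.

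The link between odd-degree cycles on a quadric and its Witt index (Lemma 3.2(b)) is known. See Colliot-Thélène's appendix to [HT], and [Oh], where it is applied to rationality questions. Disproving the integral Hodge conjecture by specialization goes back to Kollár [Ko]. Our torsion class is modelled on the torsion that Karpenko [Ka] found on Pfister neighbours using the filtration on $K_0$.

## 2. Chow groups with coefficients

Let $Y$ be a scheme of finite type over a field $F$, and let $Y_{(d)}$ be its set of points of dimension $d$. For $b\in\mathbb Z$, let $C(Y,b)$ be Rost's cycle complex for Milnor K-theory [Ros], with
$$C(Y,b)_p=\bigoplus_{y\in Y_{(b+p)}}K^M_p(F(y)),\qquad p\ge0 .$$
Its $H_0$ is $CH_b(Y)$. We write $B_b(Y)$ for its $H_1$. We use the following facts from [Ros, §§3–5 and Proposition 8.6].

* **(R1)** For $Z\subset Y$ closed, the sequence $0\to C(Z,b)\to C(Y,b)\to C(Y\setminus Z,b)\to0$ is exact.
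* **(R2)** Proper push-forward and flat pull-back are defined on these complexes, with the usual compatibilities. For a finite extension $L/F$, the composite $B_b(Y)\to B_b(Y_L)\to B_b(Y)$ is multiplication by $[L:F]$.
* **(R3)** For an affine bundle $Y'\to Y$ of rank $s$, the pull-back $C(Y,b)\to C(Y',b+s)$ is a quasi-isomorphism.
* **(R4)** Multiplication by constants gives a pairing $F^*\otimes CH_{b+1}(Y)\to B_b(Y)$, written $f\cdot z$, which is compatible with push-forward.

**Lemma 2.1.** *Let $0\le b\le n-1$, and let $\lambda\in CH_{b+1}(\mathbb P^n_F)$ be the class of a linear subspace. Every element of $B_b(\mathbb P^n_F)$ is of the form $f\cdot\lambda$ with $f\in F^*$.*

*Proof.* For $n=b+1$, the group consists of the rational functions with zero divisor, so it is $F^*$. For $n>b+1$, (R3) gives $B_b(\mathbb A^n)=B_{b-n}(\operatorname{Spec}F)=0$. Hence $B_b(\mathbb P^{n-1})\to B_b(\mathbb P^n)$ is onto by (R1). ∎

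## 3. A single quadric

Let $F$ be a field of characteristic $\ne2$, and let $q$ be a quadratic form on $F^{n+1}$, possibly degenerate or zero. Let $Q\subset\mathbb P^n_F$ be its zero scheme and $U_q=\mathbb P^n_F\setminus Q$.

Let $w(q)$ be the largest dimension of a vector subspace on which $q$ vanishes. If $q$ is the orthogonal sum of a radical of dimension $\rho$, of $m$ hyperbolic planes $\mathbb H$, and of an anisotropic form $q_{\rm an}$, then $w(q)=\rho+m$. Hence
$$2w(q)\ge n+1-\dim q_{\rm an}. \tag{1}$$

**Lemma 3.1.** *Suppose that $w(q)\ge1$ and $0\le b\le n-2$. If $b=0$, then $CH_0(Q)$ is generated by a rational point. If $b\ge1$, there is a form $q'$ with $w(q')=w(q)-1$ and zero scheme $Q'\subset\mathbb P^{n'}$, $n'\in\{n-1,n-2\}$, together with a degree-preserving surjection $CH_{b-1}(Q')\to CH_b(Q)$.*

*Proof.* If $q$ is degenerate, write $q=\langle0\rangle\perp q'$ and put $D=Q$. Otherwise write $q=xy\perp q'$ and put $D=Q\cap\{x=0\}$. In the second case $Q\setminus D\simeq\mathbb A^{n-1}$, whose $CH_b$ vanishes. So in both cases $CH_b(D)\to CH_b(Q)$ is onto.

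The scheme $D$ is the cone over $Q'$ with a rational vertex $v$, and $D\setminus v$ is a line bundle over $Q'$. We get an exact sequence
$$CH_b(v)\to CH_b(D)\to CH_{b-1}(Q')\to0 .$$
For $b=0$, it shows that $v$ generates $CH_0(D)$. For $b\ge1$, it shows that taking cones, which preserves degrees, is an isomorphism $CH_{b-1}(Q')\to CH_b(D)$. ∎

**Lemma 3.2.** *Let $b\ge0$ and $n\ge2b+2$.*

*(a) If $w(q)\ge b$, then $\deg\colon CH_b(Q)\to\mathbb Z$ is injective.*

*(b) If $w(q)\le b$, then every $b$-cycle on $Q$ has even degree.*

*Proof.* (a) Lemma 3.1 reduces us to $b=0$, and settles that case when $q$ is isotropic. For an anisotropic quadric, the degree is injective on $CH_0$ by a theorem of Swan [Sw] and Karpenko [Ka].

(b) If $q$ is anisotropic, all closed points of $Q$ have even degree by Springer's theorem [Lam, Chapter VII]. Intersecting a $b$-cycle with $b$ hyperplane classes gives the claim. If $q$ is isotropic, then $b\ge1$, and we conclude by Lemma 3.1 and induction. ∎

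Assume $b\ge0$ and $n\ge2b+2$ for the rest of this section. Put
$$N(q,b)=\{f\in F^*:\ f\cdot\lambda\text{ restricts to }0\text{ in }B_b(U_q)\}.$$
By (R1) and Lemma 2.1, there is an exact sequence
$$0\to F^*/N(q,b)\to B_b(U_q)\to CH_b(Q)\xrightarrow{\deg}\mathbb Z\to CH_b(U_q)\to0. \tag{2}$$

**Lemma 3.3.** *The group $N(q,b)$ contains all squares. It also contains all norms from finite extensions $L/F$ with $w(q_L)\ge b+2$.*

*Proof.* The class $2\lambda$ comes from $Q$. Hence so does $f^2\cdot\lambda=f\cdot(2\lambda)$.

If $w(q_L)\ge b+2$, then $\lambda_L$ comes from $Q_L$. So for $g\in L^*$, the class $g\cdot\lambda_L$ restricts to zero on $(U_q)_L$. Its push-forward $N_{L/F}(g)\cdot\lambda$ therefore restricts to zero on $U_q$. ∎

**Lemma 3.4.** *Let $F$ be finitely generated of transcendence degree $j$ over the algebraically closed field $k$.*

*(a) If $e\ge0$ and $n-2b\ge2^j+2e-2$, then $w(q)\ge b+e$.*

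*(b) If $j=0$, or if $j\ge1$ and $n-2b\ge2^{j-1}+2$, then $N(q,b)=F^*$.*

*(c) The group $B_b(U_q)$ is zero if $j=0$. It is killed by $2^{2^{j-1}+1}$ if $j\ge1$.*

*Proof.* (a) By the Tsen–Lang theorem [Lan], a form of degree $d$ over $F$ in more than $d^j$ variables has a nontrivial zero. So $\dim q_{\rm an}\le2^j$, and (1) gives $2w(q)\ge2b+2e-1$.

(b) Let $f\in F^*$. If $f\in k$, it is a square and Lemma 3.3 applies. Otherwise $f$ is transcendental over $k$. Let $\Omega$ be the algebraic closure of $k(f)$ in $\overline F$.

The field $F\Omega$ is finitely generated of transcendence degree $j-1$ over $\Omega$. Part (a), applied over $\Omega$ with $e=2$, gives $w(q_{F\Omega})\ge b+2$. Hence $w(q_L)\ge b+2$ for $L=FE$, where $E$ is a suitable finite normal extension of $k(f)$.

The norm form of $E/k(f)$ represents $f$. Indeed, with $d=[E:k(f)]$, the form $N_{E/k(f)}(g)-fz^d$ has $d+1$ variables. It has a nontrivial zero by Tsen's theorem, and such a zero has $z\ne0$.

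Write $f=N_{E/k(f)}(g)$ and $A=F\otimes_{k(f)}E$. Then $f=N_{A/F}(1\otimes g)$. Since $E/k(f)$ is normal, every residue field of the finite $F$-algebra $A$ is $F$-isomorphic to $L$. Computing the norm along a composition series of the $A$-module $A$ shows that $f$ is a product of norms from $L$. So $f\in N(q,b)$ by Lemma 3.3.

(c) Suppose first that $\dim q_{\rm an}\le1$. Then $w(q)\ge b+1$ by (1). By Lemmas 3.2(a) and 3.3 and the sequence (2), $B_b(U_q)$ is a quotient of $F^*/F^{*2}$. This settles $j=0$.

Let $j\ge1$. An anisotropic form of dimension at least 2 becomes isotropic over a quadratic extension. So a tower of at most $2^{j-1}$ quadratic extensions brings us to the case $\dim q_{\rm an}\le1$, where the group is killed by 2. Now apply (R2). ∎

## 4. Proofs of Theorems A and B

Put $s=r-1$ and $\delta=n-2i$. Define
$$\mathcal Q=\Big\{\sum_a t_aq_a(x)=0\Big\}\subset\mathbb P^s\times\mathbb P^n,\qquad U=(\mathbb P^s\times\mathbb P^n)\setminus\mathcal Q,\qquad V=\mathbb P^n\setminus X .$$
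The projection $U\to V$ is the complement of a hyperplane subbundle of $\mathbb P^s\times V$. It is therefore an affine bundle of rank $s$, and (R3) gives
$$CH_i(V)\simeq CH_{i+s}(U),\qquad B_i(V)\simeq B_{i+s}(U). \tag{3}$$

For a scheme point $y\in\mathbb P^s$, the fibre $U_y$ is the complement of the quadric defined by a form $q_y$ over $k(y)$. Let $\Phi_j\subset C(U,i+s)$ be the subcomplex spanned by the points whose image in $\mathbb P^s$ has dimension at most $j$. Then $\Phi_{-1}=0$ and $\Phi_s=C(U,i+s)$. As in [Ros, §8],
$$\Phi_j/\Phi_{j-1}=\bigoplus_{y\in\mathbb P^s_{(j)}}C(U_y,b_j),\qquad b_j=i+s-j. \tag{4}$$
Here $k(y)$ has transcendence degree $j$ over $k$. Put
$$\delta_j=n-2b_j=\delta-2(s-j).$$
If $\delta\ge2r$, then $\delta_j\ge2j+2\ge2$, so Section 3 applies to every pair $(q_y,b_j)$.

### Proof of Theorem B

We have $\delta\ge2r$ and $\delta\ge2^{s-1}+2$. We claim that
$$CH_{b_j}(U_y)=B_{b_j}(U_y)=0\qquad\text{for all }y\in\mathbb P^s_{(j)}\text{ with }j\le s-1. \tag{5}$$

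First, $\delta_j\ge2^j$. This is clear for $j=0$. For $1\le j\le s-1$, we have $2^{s-1}-2^j=\sum_{l=j}^{s-2}2^l\ge2(s-1-j)$, and therefore
$$\delta_j\ge2^{s-1}-2(s-1-j)\ge2^j .$$
By Lemma 3.4(a), $w(q_y)\ge b_j+1$. So the quadric of $q_y$ contains a $b_j$-plane, and the degree on its $CH_{b_j}$ is surjective. It is injective by Lemma 3.2(a).

Second, $\delta_j\ge2^{j-1}+2$ for $1\le j\le s-1$. For $j=1$ this follows from $\delta_1\ge4$, and for $j\ge2$ from $\delta_j\ge2^j$. Lemma 3.4(b) thus gives $N(q_y,b_j)=k(y)^*$ for $0\le j\le s-1$. Now (5) follows from (2).

By (4) and (5), $H_0(\Phi_{s-1})=H_1(\Phi_{s-1})=0$. So the quotient map $C(U,i+s)\to C(U_\eta,i)$, where $\eta$ is the generic point of $\mathbb P^s$, is an isomorphism on $H_0$ and $H_1$. With (3), we obtain isomorphisms
$$CH_i(V)\simeq CH_i(U_\eta),\qquad B_i(V)\simeq B_i(U_\eta).$$

Pulling back to $\mathbb P^s\times\mathbb P^n$ and passing to the generic fibre gives a map $C(\mathbb P^n,i)\to C(\mathbb P^n_K,i)$. It sends $C(X,i)$ into $C(Q_\eta,i)$. By (R1) we get a commutative diagram with exact rows:
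$$
\begin{array}{ccccccccc}
B_i(\mathbb P^n)&\to&B_i(V)&\to&CH_i(X)&\to&\mathbb Z&\to&CH_i(V)\\
\downarrow&&\downarrow\wr&&\downarrow&&\|&&\downarrow\wr\\
B_i(\mathbb P^n_K)&\to&B_i(U_\eta)&\to&CH_i(Q_\eta)&\to&\mathbb Z&\to&CH_i(U_\eta).
\end{array}
$$
Since $\delta\ge2^{s-1}+2$, Lemmas 2.1 and 3.4(b) show that the first arrow of the lower row is zero. Hence the first arrow of the upper row is zero too. We may therefore replace the left column by zeros, and the five lemma finishes the proof. ∎

### Proof of Theorem A

We use localized top Chern classes [Fu, §14.1]. A section of a vector bundle $\mathcal E$ of rank $e$ on a variety $Z$ defines a cycle class on its zero scheme, whose image in $CH_*(Z)$ is $c_e(\mathcal E)\cap[Z]$.

In all three parts $n\ge i+r$. Apply this construction to the section $(q_1,\dots,q_r)$ of $\mathcal O(2)^{\oplus r}$ on a linear subspace of dimension $i+r$. It gives an $i$-cycle of degree $2^r$ on $X$.

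**(1)** It remains to find an $i$-cycle of odd degree. By Lemma 3.4(a) with $j=s$ and $e=1$, the quadric $Q_\eta$ contains an $i$-plane. Let $Z\subset\mathcal Q$ be its closure, of dimension $i+s$. If $H$ and $h$ are the hyperplane classes of $\mathbb P^s$ and $\mathbb P^n$, then $\int_ZH^sh^i=1$.

Let $\mathcal E$ be the kernel of $(t_1,\dots,t_r)\colon\mathcal O^{\oplus r}\to\mathcal O(1)$ on $\mathbb P^s$. It has rank $s$, and $c_s(\mathcal E)=(-H)^s$. On $\mathcal Q$, the tuple $(q_1,\dots,q_r)$ is a section of $\mathcal E\boxtimes\mathcal O(2)$ with zero scheme $\mathbb P^s\times X$. Restrict this section to $Z$, take its localized top Chern class, and push forward to $X$. The result is an $i$-cycle of degree
$$\int_Zc_s(\mathcal E\boxtimes\mathcal O(2))\,h^i\equiv\int_ZH^sh^i=1\pmod2 .$$

**(2)** We have $2r\ge2^{r-2}+2$ for $r\le5$, and $2^{r-1}-2\ge2^{r-2}+2$ for $r\ge4$. So Theorem B applies, and it gives a degree-preserving isomorphism $CH_i(X)\simeq CH_i(Q_\eta)$. Lemma 3.4(a) with $j=s$ and $e=0$ gives $w(q_\eta)\ge i$. Lemma 3.2(a) then gives injectivity.

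**(3)** The cycle of degree $2^r$ gives the assertion on the cokernel. The kernel is a quotient of $B_i(V)\simeq B_{i+s}(U)$. By (4) and Lemma 3.4(c), this group is killed by
$$\prod_{j=1}^s2^{2^{j-1}+1}=2^{2^s-1+s},$$
which divides $2^{2^r}$. ∎

## 5. Proof of Theorem C

### 5.1. Specialization

Since $k$ is not algebraic over a finite field, it has a nontrivial valuation with residue characteristic $\ne2$. To get one, extend the 3-adic valuation of $\mathbb Q$, or the $\xi$-adic valuation of $\mathbb F_p(\xi)$ for a transcendental $\xi\in k$. Let $R$ be the valuation ring, $\mathfrak m$ its maximal ideal, and $k_0$ its residue field. The set $\mathfrak m$ is infinite and $k_0$ is algebraically closed. From now on, $t=(t_1,\dots,t_r)$ are independent variables.

**Lemma 5.1.** *Let $g_1,\dots,g_l$ be quadratic forms in $n+1$ variables with integer coefficients, and let $\mathcal L$ be their span over $k$. Suppose that a general element of $\mathcal L^r$ defines a smooth complete intersection of codimension $r$. Let $q_1^0,\dots,q_r^0$ be integral linear combinations of $g_1,\dots,g_l$ such that*
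$$w\Big(\sum_a t_aq_a^0\Big)\le b\quad\text{over }k_0(t),$$
*where $n\ge2b+2$. Then some element of $\mathcal L^r$ defines a smooth complete intersection $X$ of codimension $r$ on which every $b$-cycle has even degree.*

*Proof.* Since $\mathfrak m$ is infinite, the tuples $(q_a)$ with $q_a\in q_a^0+\mathfrak mg_1+\dots+\mathfrak mg_l$ are Zariski dense in $\mathcal L^r$. Choose one that defines a smooth complete intersection $X$.

The form $q=\sum t_aq_a$ has coefficients in the valuation ring $R[t]_{\mathfrak mR[t]}$ of $k(t)$, whose residue field is $k_0(t)$. It reduces to $\sum t_aq_a^0$. The scheme of $(b+1)$-dimensional subspaces on which $q$ vanishes is proper over this ring. So such a subspace over $k(t)$ would specialize to one over $k_0(t)$. Hence $w(q)\le b$ over $k(t)$.

A $b$-cycle on $X$ gives a $b$-cycle of the same degree on the quadric $q=0$ over $k(t)$. This degree is even by Lemma 3.2(b). ∎

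### 5.2. Linear families with a large anisotropic part

Let $S=\{a_0,\dots,a_{2e}\}\subset\{1,\dots,r\}$ be a subset of odd cardinality. Put $e(S)=e$ and $t_S=\prod_{a\in S}t_a$. In the variables $x_0,\dots,x_e,y_1,\dots,y_e$, define
$$\varphi_S=t_{a_0}x_0x_e+\sum_{l=1}^e y_l\,\big(t_{a_{2l-1}}x_{l-1}-t_{a_{2l}}x_l\big).$$
This form is linear in $t$.

Over $k_0(t)$, replace $x_1,\dots,x_e$ by the coordinates $z_l=t_{a_{2l-1}}x_{l-1}-t_{a_{2l}}x_l$. Then $x_e$ equals $x_0\prod_l(t_{a_{2l-1}}/t_{a_{2l}})$ plus a linear combination of the $z_l$. The resulting terms $x_0z_l$ are absorbed by adding multiples of $x_0$ to the $y_l$. Therefore
$$\varphi_S\simeq\langle t_S\rangle\perp e(S)\,\mathbb H .$$

Let $\mathcal S$ be a set of odd subsets, and let $m\ge e(\mathcal S):=\sum_{S\in\mathcal S}e(S)$. Let $\varphi_{\mathcal S,m}$ be the sum, in disjoint sets of variables, of the forms $\varphi_S$ for $S\in\mathcal S$ and of $m-e(\mathcal S)$ copies of $t_1xy$. This form has $m$ variables of type $y$ and $m+|\mathcal S|$ variables of type $x$. Each of its monomials contains a variable of type $x$. Over $k_0(t)$,
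$$\varphi_{\mathcal S,m}\simeq\langle t_S\rangle_{S\in\mathcal S}\perp m\,\mathbb H. \tag{6}$$

A diagonal form whose entries $t_S$ come from distinct subsets $S$ is anisotropic over $k_0(t)$. Indeed, fix a monomial order. For nonzero polynomials $f_S$, the leading monomials of the $t_Sf_S^2$ have distinct exponent vectors modulo 2, so they cannot cancel.

Finally, there are $2^{r-1}$ odd subsets, and each index lies in $2^{r-2}$ of them. Hence
$$\sum_{S\text{ odd}}e(S)=\tfrac12\big(r2^{r-2}-2^{r-1}\big)=(r-2)2^{r-3}. \tag{7}$$

### 5.3. Proof of Theorem C(1)

Choose a set $\mathcal S$ of $\delta+1$ odd subsets with $e(\mathcal S)\le i$. In the general case this is possible by (7), since $\delta+1\le2^{r-1}$. For $(r,n,i)=(4,9,2)$ we have $\delta=5$, and we take the four singletons and two triples.

The form $\varphi_{\mathcal S,i}$ has $2i+\delta+1=n+1$ variables, and $w(\varphi_{\mathcal S,i})=i$ by (6). Apply Lemma 5.1 with $b=i$, taking for $g_1,\dots,g_l$ all quadratic monomials. This gives the required variety.

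Over $\mathbb C$, consider the smooth complete intersections that contain an $i$-dimensional subscheme of odd degree. By properness of relative Hilbert schemes, they form a countable union of closed subsets of the irreducible parameter space. Our example lies in none of these subsets, so neither does a very general member. ∎

### 5.4. Proof of Theorem C(2)

We construct a smooth $X$ with no $(i-1)$-cycle of odd degree. It will contain two $i$-dimensional subvarieties of degree 4 that are distinguished by a parity in their Hilbert polynomials.

**Step 1: the special form.** Let $M=(M_{ab})$ be a symmetric $3\times3$ matrix of variables, and let $u,v,z$ be three more variables. In these nine variables put
$$\psi=t_1(M_{22}M_{33}-M_{23}^2)+t_2(M_{11}M_{33}-M_{13}^2)+t_3(M_{11}M_{22}-M_{12}^2)+t_4(uv-z^2).$$
The part involving the diagonal entries of $M$ equals
$$t_3\Big(M_{11}+\frac{t_1}{t_3}M_{33}\Big)\Big(M_{22}+\frac{t_2}{t_3}M_{33}\Big)-\frac{t_1t_2}{t_3}M_{33}^2 .$$
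Since $-1$ is a square in $k_0$, it follows that over $k_0(t)$
$$\psi\simeq\langle t_1,t_2,t_3,t_4,t_1t_2t_3\rangle\perp2\,\mathbb H .$$

Put $m=i-3$. Choose a set $\mathcal S$ of $\delta-2$ odd subsets, all different from $\{1\},\{2\},\{3\},\{4\},\{1,2,3\}$, with $e(\mathcal S)\le m$. In the general case there are enough subsets because $\delta+3\le2^{r-1}$, and (7) gives $e(\mathcal S)\le(r-2)2^{r-3}-1\le m$. For $(r,n,i)=(5,30,10)$ we have $\delta=10$ and $m=7$, and we take $\{5\}$ and seven triples.

Define $q^0_1,\dots,q^0_r$ by
$$\sum_a t_aq_a^0=\psi\perp\varphi_{\mathcal S,m}.$$
This form has $9+m+(m+\delta-2)=n+1$ variables. By §5.2, its invariant $w$ over $k_0(t)$ is $m+2=i-1$.

**Step 2: the linear system.** Let $\mathcal L$ be spanned by the $2\times2$ minors of $M$, the form $uv-z^2$, and all quadratic monomials containing a variable of type $x$. Each $q_a^0$ is an integral combination of these generators. The reduced base locus of $\mathcal L$ is
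$$Y=\{x=0,\ \operatorname{rank}M\le1,\ uv=z^2\}\subset\mathbb P^n .$$
It is the join of a Veronese surface, a conic, and the linear space $\mathbb P^{m-1}$ with coordinates $y$. So $Y$ is integral, of dimension $m+4=i+1$ and degree 8.

We show that a general element of $\mathcal L^r$ defines a smooth complete intersection. For a point $P\in\mathbb P^n$, let $\rho(P)$ be the dimension of the space of differentials at $P$ of those members of $\mathcal L$ that vanish at $P$. Let $\Sigma_P\subset\mathcal L^r$ be the set of tuples that vanish at $P$ and have linearly dependent differentials there. When $\rho(P)\ge r$, the codimension of $\Sigma_P$ is $\rho(P)-r+1$ for $P\in Y$, and $\rho(P)+1$ for $P\notin Y$.

We bound $\rho(P)$ as follows.

* If some $x$-coordinate of $P$ is nonzero, its products with linear forms give $\rho(P)=n$.
* If $x=0$ at $P$, multiply the $x$-variables by a coordinate that is nonzero at $P$. This gives $m+\delta-2$ independent differentials.
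* If moreover $P\in Y$ and $(M,u,v,z)\ne0$ at $P$, a minor of $M$ or the form $uv-z^2$ gives one more.

Using $\delta\ge2r$ and $r\ge5$, we obtain this table.

| Stratum | Dimension | Lower bound for $\operatorname{codim}\Sigma_P$ |
|---|---|---|
| $x\ne0$ | $n$ | $n+1$ |
| $x=0,\ P\notin Y$ | $m+8$ | $m+\delta-1\ge m+9$ |
| $P\in Y,\ (M,u,v,z)\ne0$ | $m+4$ | $m+\delta-r\ge m+5$ |
| $P\in Y,\ (M,u,v,z)=0$ | $m-1$ | $m+\delta-r-1\ge m+4$ |

In every row the codimension exceeds the dimension. Hence the union of the $\Sigma_P$ is not dense in $\mathcal L^r$, which proves the smoothness claim.

Lemma 5.1, with $b=i-1$, now gives a smooth complete intersection $X\supset Y$ of $r$ quadrics such that
$$\text{every }(i-1)\text{-cycle on }X\text{ has even degree.} \tag{8}$$

**Step 3: a class killed by 2.** Let
$$Z_1=(Y\cap\{u=0\})_{\rm red},\qquad Z_2=(Y\cap\{M_{33}=0\})_{\rm red}.$$
Then $Z_1$ is the join of the Veronese surface, a point and $\mathbb P^{m-1}$, while $Z_2$ is the join of two conics and $\mathbb P^{m-1}$. Both are integral of dimension $i$ and degree 4.

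Since $\deg Y=8$, the two hyperplane sections have cycles $2Z_1$ and $2Z_2$. Thus $2Z_1-2Z_2$ is the divisor of the rational function $u/M_{33}$ on $Y$. The class
$$\tau=[Z_1]-[Z_2]\in CH_i(X)$$
therefore satisfies $2\tau=0$.

**Step 4: the class is nonzero.** For a coherent sheaf $\mathcal F$ on $X$, write its Hilbert polynomial as
$$\chi(\mathcal F(l))=\sum_{j\ge0}d_j(\mathcal F)\binom{l+j}{j},\qquad d_j(\mathcal F)\in\mathbb Z .$$
Each $d_j$ is a homomorphism on the Grothendieck group of coherent sheaves. Let $G_j$ be the subgroup generated by sheaves with support of dimension at most $j$.

If the support of $\mathcal F$ has dimension at most $i-1$, then $d_{i-1}(\mathcal F)$ is the degree of the $(i-1)$-cycle of $\mathcal F$. So $d_{i-1}$ is even on $G_{i-1}$, by (8). The assignment $[Z]\mapsto[\mathcal O_Z]$ defines a homomorphism $CH_i(X)\to G_i/G_{i-1}$ [Fu, Example 15.1.5]. We therefore obtain a homomorphism
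$$\varepsilon\colon CH_i(X)\to\mathbb Z/2,\qquad [Z]\mapsto d_{i-1}(\mathcal O_Z)\bmod2 .$$

The Hilbert series of the Veronese surface is $(1+3T)/(1-T)^3$, and that of a conic is $(1+T)/(1-T)^2$. Hilbert series multiply under joins in independent variables. So the Hilbert series of $Z_1$ and $Z_2$ are, respectively,
$$\frac{1+3T}{(1-T)^{i+1}}=\frac4{(1-T)^{i+1}}-\frac3{(1-T)^i}$$
and
$$\frac{(1+T)^2}{(1-T)^{i+1}}=\frac4{(1-T)^{i+1}}-\frac4{(1-T)^i}+\frac1{(1-T)^{i-1}} .$$
The coefficient of $T^l$ in $(1-T)^{-j-1}$ is $\binom{l+j}j$. Hence $d_{i-1}(\mathcal O_{Z_1})=-3$ and $d_{i-1}(\mathcal O_{Z_2})=-4$. It follows that $\varepsilon(\tau)=1$, so $\tau$ has order exactly 2.

The algebraically trivial classes form a divisible group, since they are generated by images of the groups of $k$-points of Jacobians. So $\varepsilon$ vanishes on them, and $\tau$ is not algebraically trivial. ∎

Over $\mathbb C$, the class $\tau$ is homologically trivial, because it has degree 0 and $2i<\dim X$. It is thus an element of order 2 in the Griffiths group of a smooth Fano complete intersection.

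## 6. Proof of Corollary D

(1) The condition $i<\kappa$ means $n-2i\ge2r$. For $r\le4$ we have $2r\ge2^{r-1}$, so the degree is an isomorphism by Theorem A(1) and (2). For $r\ge5$ we have $2r\le2^{r-1}-3$, and Theorem C(2) with $\delta=2r$ gives nonzero torsion in some $CH_i(X)$ with $i<\kappa$.

(2) We use the Lefschetz hyperplane theorem. For $2i>\dim X$, the group $H_{2i}(X,\mathbb Z)$ is generated by a linear section. For $2i<\dim X$, that is, for $n-2i\ge r+1$, the degree identifies $H_{2i}(X,\mathbb Z)$ with $\mathbb Z$, and all its classes are Hodge classes. In this second range, the integral Hodge conjecture says exactly that $\deg\colon CH_i(X)\to\mathbb Z$ is onto.

For $r\le3$ this holds by Theorem A(1), since $r+1\ge2^{r-1}$. For every $r\ge4$ it fails for the examples of Theorem C(1), which include $(r,n,i)=(4,9,2)$. ∎

## References

[BT] M. Bernardara, G. Tabuada, *Chow groups of intersections of quadrics via homological projective duality and (Jacobians of) noncommutative motives*, arXiv:1310.6020.

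[CL] J.-L. Colliot-Thélène, M. Levine, *Une version du théorème d'Amer et Brumer pour les zéro-cycles*, arXiv:0911.4644.

[ELV] H. Esnault, M. Levine, E. Viehweg, *Chow groups of projective varieties of very small degree*, Duke Math. J. 87 (1997).

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[HI] A. Hirschowitz, J. Iyer, *Hilbert schemes of fat r-planes and the triviality of Chow groups of complete intersections*, arXiv:0903.5018.

[HT] B. Hassett, Yu. Tschinkel, *Rationality of complete intersections of two quadrics*, with an appendix by J.-L. Colliot-Thélène, arXiv:1903.08979.

[Ka] N. Karpenko, *Algebro-geometric invariants of quadratic forms*, Leningrad Math. J. 2 (1991).

[Ko] J. Kollár, in *Trento examples*, Classification of Irregular Varieties, Lecture Notes in Math. 1515, Springer, 1992.

[Lam] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, AMS, 2005.

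[Lan] S. Lang, *On quasi algebraic closure*, Ann. of Math. 55 (1952).

[MP] C. Minoccheri, X. Pan, *1-cycles on Fano varieties*, arXiv:1711.09987.

[MR] P. Montero, I. Rosas-Soto, *Algebraic cycles on some Fano varieties. Part II: Hodge structures of level one*, arXiv:2611.35061.

[Oh] Y. Ohmiya, *Odd-degree cycles and rationality of Peskine sixfolds of discriminant 24*, arXiv:2611.18921.

[Ot] A. Otwinowska, *Remarques sur les cycles de petite dimension de certaines intersections complètes*, C. R. Acad. Sci. Paris Sér. I 329 (1999).

[Pa] K. Paranjape, *Cohomological and cycle-theoretic connectivity*, Ann. of Math. 139 (1994).

[Roi] A. A. Roitman, *Rational equivalence of zero-dimensional cycles*, Mat. Zametki 28 (1980).

[Ros] M. Rost, *Chow groups with coefficients*, Doc. Math. 1 (1996).

[Sw] R. Swan, *Zero cycles on quadric hypersurfaces*, Proc. Amer. Math. Soc. 107 (1989).

[TZ] Z. Tian, H. R. Zong, *One cycles on rationally connected varieties*, arXiv:1209.4342.

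[Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge Univ. Press, 2003.
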